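\documentclass[a4paper,11pt]{amsart}

\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\Mat}{\operatorname{Mat}_2(\R)}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\pr}{\operatorname{pr}}
\newcommand{\C}{\operatorname{C}}
\newcommand{\scrA}{\mathcal{A}}
\newcommand{\scrD}{\mathcal{D}}
\newcommand{\scrO}{\mathcal{O}}
\newcommand{\il}{\mathfrak{l}}
\newcommand{\lsl}{\mathfrak{sl}}
\newcommand{\trans}{{}^{\mathrm t}}
\newcommand{\ve}{\varepsilon}
\newcommand{\vece}{\boldsymbol{e}}
\newcommand{\vecf}{\boldsymbol{f}}
\newcommand{\vecb}{\boldsymbol{b}}
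\newcommand{\vecc}{\boldsymbol{c}}
\newcommand{\vecd}{\boldsymbol{d}}
\newcommand{\vecu}{\boldsymbol{u}}
\newcommand{\vecv}{\boldsymbol{v}}
\newcommand{\vecw}{\boldsymbol{w}}
\newcommand{\vecx}{\boldsymbol{x}}
\newcommand{\vecy}{\boldsymbol{y}}
\newcommand{\vecz}{\boldsymbol{z}}
\newcommand{\vecalf}{\boldsymbol{\alpha}}
\newcommand{\bn}{\mathbf{0}}
\newcommand{\cmatr}[2]{\begin{pmatrix} #1 \\ #2 \end{pmatrix}}
\newcommand{\matr}[4]{\begin{pmatrix} #1 & #2 \\ #3 & #4 \end{pmatrix}}

\title[Triples of values of a binary quadratic form]{An equidistribution result for lattice triangles and an Oppenheim type theorem for triples of values of a binary quadratic form}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $Q$ be a positive definite binary quadratic form which is not a multiple of a rational form. We attach an affine lattice to each triangle of area $\frac12$ in $\Z^2$, and prove that these affine lattices become equidistributed. We deduce that the pairs $(Q(\vecy)-Q(\vecx),Q(\vecz)-Q(\vecx))$ with $\vecx,\vecy,\vecz\in\Z^2$ are dense in $\R^2$, and give an asymptotic count of the triples of any fixed area. No Diophantine condition is needed. In particular, the distinct Laplace eigenvalues of every irrational flat $2$-torus satisfy $\liminf(\lambda_{j+2}-\lambda_j)=0$.
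\end{abstract}

\maketitle

\section{Introduction}

Since Margulis' proof of the Oppenheim conjecture \cite{Margulis} and Ratner's description of orbit closures \cite{Ratner}, unipotent flows have been the main tool for studying the values of real quadratic forms in few variables. The method starts from the group of linear maps which preserve the forms in question, and it needs this group to contain unipotent elements; cf.\ \cite{Gorodnik} for the case of systems of forms. In the present paper we consider the system
\begin{align}\label{SYSTEM}
\bigl(Q(\vecy)-Q(\vecx),\,Q(\vecz)-Q(\vecx)\bigr),\qquad \vecx,\vecy,\vecz\in\Z^2,
\end{align}
where $Q$ is a positive definite binary form. These two forms in six variables govern the three-level statistics of the spectrum of a flat torus, and their common symmetry group $\operatorname{O}(Q)^3$ is \textit{compact}. We will show that, once the area of the triangle $\vecx,\vecy,\vecz$ is fixed, the system is nevertheless controlled by a unipotent flow, on a torus bundle over the product of two copies of $\SL(2,\R)/\SL(2,\Z)$.

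Let us describe the setting. Write $Q(\vecv)=\trans\vecv A\vecv$, with $A$ a positive definite symmetric $2\times2$ matrix. We call $Q$ \textit{irrational} if $A$ is not a real multiple of a rational matrix. We allow an arbitrary shift $\vecalf\in\R^2$, and put
\begin{align*}
Q_{\vecalf}(\vecx)=Q(\vecx-\vecalf).
\end{align*}
For $\vece,\vecf\in\R^2$ we denote by $[\vece,\vecf]\in\Mat$ the matrix whose \textit{rows} are $\trans\vece$ and $\trans\vecf$. An element $\gamma=[\vece,\vecf]$ of $\SL(2,\Z)$ corresponds to the family of triangles $\vecx,\vecx+\vece,\vecx+\vecf$ $(\vecx\in\Z^2)$, and along this family the two differences are affine functions of $\vecx$:
\begin{align}\label{DIFF}
\cmatr{Q_{\vecalf}(\vecx+\vece)-Q_{\vecalf}(\vecx)}{Q_{\vecalf}(\vecx+\vecf)-Q_{\vecalf}(\vecx)}
=2\gamma A(\vecx-\vecalf)+\cmatr{Q(\vece)}{Q(\vecf)}.
\end{align}
Thus, as $\vecx$ varies, the vector \eqref{DIFF} runs through $2\Lambda_\gamma$, where
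\begin{align}\label{LAMBDADEF}
\Lambda_\gamma:=\gamma A(\Z^2-\vecalf)+\frac12\cmatr{Q(\vece)}{Q(\vecf)}.
\end{align}
If $\det A=1$ then $\Lambda_\gamma$ belongs to the space $\scrA$ of affine lattices of covolume one in $\R^2$. Let $\nu$ be the invariant probability measure on $\scrA$; it is obtained by taking a Haar random lattice and translating it uniformly at random. Let $\omega$ be the locally finite measure on $\Mat$ given by
\begin{align*}
\int\psi\,d\omega=\int_{\R^2}\int_\R\psi\bigl([\vece,y\vece]\bigr)\,dy\,d\vece.
\end{align*}

\begin{thm}\label{EQUITHM}
Let $Q$ be irrational with $\det A=1$, and let $\vecalf\in\R^2$. Then for any $\psi\in\C_c(\Mat)$ and $F\in\C_c(\scrA)$,
\begin{align}\label{EQUITHMRES}
\lim_{T\to\infty}\frac1{T^2}\sum_{\gamma\in\SL(2,\Z)}\psi(T^{-1}\gamma)\,F(\Lambda_\gamma)
=\frac6{\pi^2}\int\psi\,d\omega\int_{\scrA}F\,d\nu.
\end{align}
\end{thm}

The linear parts $\gamma A\Z^2$ form an orbit of $\SL(2,\Z)$ in the space of lattices, and the equidistribution of such orbits is known; cf.\ Oh \cite{Oh}. The new point concerns the translation vector in \eqref{LAMBDADEF}, which is quadratic in $\gamma$, so that the $\Lambda_\gamma$ do not themselves form an orbit. In Section \ref{LIFTSEC} we express this vector through a cubic tensor built from $Q$. This exhibits $\Lambda_\gamma$ as a function of a point on an $\SL(2,\R)$-orbit in a larger homogeneous space. The closure of that orbit is studied in Section \ref{CLOSURESEC}. Two obstructions to equidistribution have to be excluded, one in the base and one in the torus fiber, and each turns out to force $Q$ to be a multiple of a rational form. The theorem then follows in Section \ref{EQUISEC} from a result of Shah \cite{Shah}, by the unfolding technique of \cite{DRS}, \cite{EMc}, \cite{Oh}. The use of Ratner's theory on $\scrA$ to handle a nonlinear translation vector goes back to Elkies and McMullen \cite{EM}.

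\vspace{5pt}

Our application concerns the spacings between the values $Q_{\vecalf}(\vecx)$, $\vecx\in\Z^2$. These are the eigenvalues of the Laplacian on a flat $2$-torus, with $\vecalf$ describing quasi-periodic boundary conditions. Berry and Tabor \cite{BT} conjectured that, once the symmetries are removed, their local statistics are generically those of a Poisson process.

For \textit{pairs} of values much is known. Margulis' theorem, applied to the form $Q(\vecy)-Q(\vecx)$, shows that the differences of values of any irrational $Q$ are dense in $\R$. The pair correlation was shown to be Poissonian by Sarnak \cite{Sarnak} for almost all $Q$, and by Eskin, Margulis and Mozes \cite{EMM} for Diophantine $Q$. Cf.\ also \cite{Marklof}, \cite{MM} for $\vecalf\neq\bn$, and \cite{LMW} for a rate of convergence. For \textit{triples}, the closest earlier work is that of Aistleitner, Blomer and Radziwi\l\l\ \cite{ABR}. They evaluate the triple correlation on average over $Q$, and deduce that its limit superior is at least Poissonian for almost every $Q$. This gives no information about any particular form, and the lack of deterministic results on triples is pointed out in \cite[Sec.\ 1.1]{KMW}. Fourier analytic methods apply to individual systems such as \eqref{SYSTEM} when $Q$ has many variables; cf.\ M\"uller \cite{Muller}. We know of no earlier result which shows, for an arbitrary irrational binary form, that three distinct values can lie in an arbitrarily short interval.

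For $D\in\Z^+$, $\Omega\subset\R^2$ and $E>0$, let $N_D(\Omega,E)$ be the number of triples $(\vecx,\vecy,\vecz)\in(\Z^2)^3$ which satisfy
\begin{align*}
\det[\vecy-\vecx,\vecz-\vecx]=D,\qquad Q_{\vecalf}(\vecx)\leq E,\qquad
\cmatr{Q_{\vecalf}(\vecy)-Q_{\vecalf}(\vecx)}{Q_{\vecalf}(\vecz)-Q_{\vecalf}(\vecx)}\in\Omega.
\end{align*}
We write $|\Omega|$ for the area of $\Omega$, $\sigma_1(D)$ for the sum of the divisors of $D$, and $\mathrm B$ for Euler's beta function.

\begin{thm}\label{COUNTTHM}
Let $Q$ be any irrational positive definite binary quadratic form, let $\vecalf\in\R^2$ and $D\in\Z^+$, and let $\Omega\subset\R^2$ be a bounded Borel set whose boundary has area zero. Then
\begin{align}\label{COUNTTHMRES}
\lim_{E\to\infty}\frac{N_D(\Omega,E)}{E^{1/3}}
=\frac{9\,\mathrm B(\frac13,\frac13)}{2^{1/3}\,\pi}\cdot\frac{\sigma_1(D)}{D^{4/3}}\cdot\frac{|\Omega|}{(\det A)^{7/6}}.
\end{align}
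\end{thm}

In particular we obtain the analogue of the Oppenheim conjecture for the system \eqref{SYSTEM}.

\begin{cor}\label{DENSECOR}
The set of vectors \eqref{SYSTEM} is dense in $\R^2$ if and only if $Q$ is irrational.
\end{cor}

\begin{cor}\label{GAPCOR}
Let $\lambda_1<\lambda_2<\cdots$ be the distinct values of $Q_{\vecalf}$ on $\Z^2$, where $Q$ is irrational and $\vecalf$ is arbitrary. Then
\begin{align}\label{GAPCORRES}
\liminf_{j\to\infty}\,(\lambda_{j+2}-\lambda_j)=0.
\end{align}
Thus \eqref{GAPCORRES} holds for the distinct Laplace eigenvalues of a flat $2$-torus if and only if its quadratic form is irrational. It also holds for the distinct Dirichlet eigenvalues of any rectangle whose squared aspect ratio is irrational.
\end{cor}

\begin{remark}
Most of the triples counted in Theorem \ref{COUNTTHM} lie close to an arc of length about $R^{1/3}$ on an ellipse of radius $R\asymp E^{1/2}$. This is the classical threshold for three lattice points on an arc of a circle; cf.\ \cite{CG} for the circles $x_1^2+x_2^2=R^2$.
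\end{remark}

\begin{remark}
Adding \eqref{COUNTTHMRES} over $D$ shows that, if $|\Omega|>0$, the number of triples of unrestricted area grows faster than any constant times $E^{1/3}$. The Berry--Tabor conjecture predicts that this number has order $E$, the main contribution coming from $D\asymp E$. We do not prove this, since our results give no uniformity in $D$. We also obtain no rate of convergence, and no result on four or more values.
\end{remark}

\section{Some notation}\label{NOTSEC}

The notations $U\ll V$ and $U=O(V)$ both mean $|U|\leq CV$, where the constant $C$ may depend on $Q$, on $\Omega$ and on the test functions. We write $\|\cdot\|$ for the Euclidean norm and the associated operator norm. Until Section \ref{GENERALSEC} we assume that $Q$ is irrational and that $\det A=1$.

Set $G_0=\SL(2,\R)$, $\Gamma_0=\SL(2,\Z)$, $X_0=G_0/\Gamma_0$, and
\begin{align*}
u(x)=\matr1x01,\quad u^-(y)=\matr10y1,\quad a(r)=\matr r00{r^{-1}},\quad J=\matr0{-1}10.
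\end{align*}
We normalize the Haar measure of $G_0$ by
\begin{align}\label{HAAR}
dg=|r|\,dr\,dx\,dy\qquad\text{for}\quad g=u^-(y)a(r)u(x)=\matr r{rx}{yr}{yrx+r^{-1}}.
\end{align}
In other words $dg=d\vece\,dy$, where $\vece$ is the first row of $g$, and $y$ is the coordinate, in units of $\vece$, along the line of possible second rows. As $dg$ is invariant under transposition, the same description holds with columns in place of rows. In this normalization $X_0$ has volume $\pi^2/6$.

For each primitive $\vece\in\Z^2$ we fix $\gamma_{\vece}=[\vece,\vecf_{\vece}]\in\Gamma_0$ with $|\vece\cdot\vecf_{\vece}|\leq\frac12\|\vece\|^2$; then $\|\gamma_{\vece}\|\ll\|\vece\|$. The elements of $\Gamma_0$ with first row $\vece$ are
\begin{align}\label{FIRSTROW}
u^-(n)\gamma_{\vece}=[\vece,\vecf_{\vece}+n\vece],\qquad n\in\Z.
\end{align}
At most $O(T/\|\vece\|)$ of them have norm $\leq T$, and none if $\|\vece\|>T$. In particular $\Gamma_0$ has $O(T^2)$ elements of norm $\leq T$.

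For a lattice $\Lambda$ of covolume one whose shortest non-zero vector has length $\ell$, we put $\kappa(\Lambda)=\max(1,\ell^{-1})$. We use the same notation for the translates of $\Lambda$. The sets $\{\kappa\leq K\}\subset\scrA$ are compact, by Mahler's criterion. Any translate of $\Lambda$ lies on parallel lines at distance $\ell^{-1}\gg1$ from each other, with spacing $\ell$ along each line. Hence for any bounded set $\Omega$,
\begin{align}\label{COUNTBOUND}
\#(\Lambda\cap\Omega)\ll\kappa(\Lambda),\qquad\forall\Lambda\in\scrA.
\end{align}

\section{Lifting to a torus bundle}\label{LIFTSEC}

Write $\langle\vecv,\vecw\rangle=\trans\vecv A\vecw$, and define a symmetric trilinear map $\tau:(\R^2)^3\to\R^2$ by
\begin{align}\label{TAUDEF}
\tau(\vecu,\vecv,\vecw)=\tfrac16J\bigl(\langle\vecv,\vecw\rangle\vecu+\langle\vecu,\vecw\rangle\vecv+\langle\vecu,\vecv\rangle\vecw\bigr).
\end{align}

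\begin{lem}\label{CUBICLEM}
For any $g=[\vece,\vecf]\in G_0$,
\begin{align}\label{CUBICLEMRES}
\frac12\cmatr{Q(\vece)}{Q(\vecf)}=g\Bigl(\tau(\vece,\vecf,\vecf-\vece)+\tfrac13A(\vece+\vecf)\Bigr).
\end{align}
\end{lem}

\begin{proof}
We have $\vece\cdot J\vece=\vecf\cdot J\vecf=0$ and $\vecf\cdot J\vece=-\vece\cdot J\vecf=\det g=1$. Hence
\begin{align*}
\vece\cdot\tau(\vece,\vecf,\vecf-\vece)&=-\tfrac16\bigl(\langle\vece,\vecf-\vece\rangle+\langle\vece,\vecf\rangle\bigr)=\tfrac16Q(\vece)-\tfrac13\langle\vece,\vecf\rangle,\\
\vecf\cdot\tau(\vece,\vecf,\vecf-\vece)&=\tfrac16\bigl(\langle\vecf,\vecf-\vece\rangle-\langle\vece,\vecf\rangle\bigr)=\tfrac16Q(\vecf)-\tfrac13\langle\vece,\vecf\rangle.
\end{align*}
Adding $\frac13\langle\vece,\vece+\vecf\rangle$ to the first line and $\frac13\langle\vecf,\vece+\vecf\rangle$ to the second gives \eqref{CUBICLEMRES}.
\end{proof}

Let $\vecb_1,\vecb_2$ be the standard basis of $\R^2$. Put $W_j=\Sym^j(\R^2)$ and
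\begin{align*}
W=W_3\oplus W_1\oplus W_0,
\end{align*}
and let $\rho$ be the natural representation of $G_0$ on $W$. The lattice $W(\Z)$ spanned by the monomials in $\vecb_1,\vecb_2$ is preserved by $\rho(\Gamma_0)$. We set
\begin{align*}
M=\Hom(W,\R^2)=M_3\oplus M_1\oplus M_0,\qquad M_j=\Hom(W_j,\R^2),
\end{align*}
and $M(\Z)=\Hom(W(\Z),\Z^2)$, $M_j(\Z)=M_j\cap M(\Z)$. The group $G_0^2=G_0\times G_0$ acts on $M$ by
\begin{align*}
(g_1,g_2)\cdot m=g_2\,m\,\rho(\trans g_1).
\end{align*}
Each $M_j$ is an outer tensor product of two absolutely irreducible representations. Thus $M_3,M_1,M_0$ are irreducible $G_0^2$-modules, of dimensions $8,4,2$. We define
\begin{align*}
G=G_0^2\ltimes M,\qquad\Gamma=\Gamma_0^2\ltimes M(\Z),\qquad X=G/\Gamma,
\end{align*}
the product in $G$ being
\begin{align*}
(g_1,g_2,m)(g_1',g_2',m')=\bigl(g_1g_1',\,g_2g_2',\,m+g_2\,m'\rho(\trans g_1)\bigr).
\end{align*}
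Then $\Gamma$ is a lattice in $G$, and the natural projection $\pr:X\to X_0^2$ is a bundle with compact torus fibers. We identify $G_0$ with the diagonal subgroup $H=\{(h,h,0):h\in G_0\}$ of $G$, so that $G_0$ acts on $X$.

Regard $\tau$ as an element of $M_3$, and put
\begin{align*}
\xi=\bigl(\tau,\tfrac13A,-A\vecalf\bigr)\in M,\qquad
w_0=\bigl(\vecb_1\vecb_2(\vecb_2-\vecb_1),\ \vecb_1+\vecb_2,\ 1\bigr)\in W(\Z).
\end{align*}
For $\gamma=[\vece,\vecf]$ we have $\rho(\trans\gamma)w_0=(\vece\vecf(\vecf-\vece),\vece+\vecf,1)$. Hence Lemma \ref{CUBICLEM} turns \eqref{LAMBDADEF} into
\begin{align}\label{LAMBDAFORMULA}
\Lambda_\gamma=\gamma\bigl(A\Z^2+\xi\rho(\trans\gamma)w_0\bigr).
\end{align}
This should be compared with the $H$-orbit of the point
\begin{align*}
p_0:=(1,A,\xi)\Gamma\in X,
\end{align*}
which is given by
\begin{align}\label{ORBIT}
hp_0=\bigl(h,\,hA,\,h\xi\rho(\trans h)\bigr)\Gamma,\qquad h\in G_0.
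\end{align}

\section{The closure of the orbit}\label{CLOSURESEC}

We use two results from homogeneous dynamics. Since $H$ is generated by unipotent one-parameter subgroups, Ratner's theorem \cite{Ratner} provides a closed connected subgroup $L$ with $H\subset L\subset G$, such that $\overline{Hp_0}=Lp_0$ and this orbit carries an $L$-invariant probability measure $\mu$. Next, $Hp_0$ is dense in the finite volume homogeneous space $Lp_0$, and so Shah's theorem \cite[Thm.\ 1.4]{Shah} gives\footnote{Convergence along the powers of $a(2)$ is enough for \eqref{SHAH}, since the functions $p\mapsto\Phi(a(t)p)$, $1\leq t\leq2$, form a compact family in the supremum norm.}
\begin{align}\label{SHAH}
\lim_{T\to\infty}\int_\R\phi(x)\,\Phi\bigl(a(T)u(x)p_0\bigr)\,dx=\int_\R\phi\,dx\int_X\Phi\,d\mu
\end{align}
for all $\phi\in\C_c(\R)$ and $\Phi\in\C_c(X)$. We will not need to determine $L$ completely; the following two lemmata suffice. Let $\il$ be the Lie algebra of $L$.

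\begin{lem}\label{BASELEM}
The projection of $L$ to $G_0^2$ is onto. In particular $\pr_*\mu$ is the invariant probability measure on $X_0^2$.
\end{lem}

\begin{proof}
The quotient of $\lsl(2,\R)^2$ by its diagonal is an irreducible module for the diagonal. Hence the projection of $L$ is either $H$ or $G_0^2$. Suppose that it is $H$. Then $\pr_*\mu$ is an invariant probability measure on the single orbit $H\pr(p_0)$. Therefore the stabilizer $\Gamma_0\cap A\Gamma_0A^{-1}$ is a lattice in $G_0$, and so it has finite index in $\Gamma_0$. In particular it contains $u(N)$ and $u^-(N)$ for some $N\in\Z^+$.

Writing $E_{ij}$ for the elementary matrices, we conclude that $A^{-1}E_{12}A$ and $A^{-1}E_{21}A$ are rational. Taking products, $A^{-1}E_{ij}A$ is rational for all $i,j$. The entries of these matrices are all the products of an entry of $A^{-1}$ with an entry of $A$. Thus $A$ is a multiple of a rational matrix, contrary to our assumption.
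\end{proof}

\begin{lem}\label{FIBERLEM}
The group $L$ contains $M_3$.
\end{lem}

\begin{proof}
Since $M$ is an abelian normal subgroup of $G$, Lemma \ref{BASELEM} implies that $\il\cap M$ is a $G_0^2$-submodule of $M$. It is therefore a sum of some of the $M_j$. Suppose that it does not contain $M_3$; then $\il\cap M\subset M_1\oplus M_0$. We pass to the quotients
\begin{align*}
G'=G/(M_1\oplus M_0)=G_0^2\ltimes M_3,\qquad\Gamma'=\Gamma_0^2\ltimes M_3(\Z).
\end{align*}
The image of $\il$ in the Lie algebra of $G'$ is the graph of a cocycle $c:\lsl(2,\R)^2\to M_3$. By Whitehead's lemma there is some $m\in M_3$ such that $c(Y)=Y\cdot m$ for all $Y$. As $H\subset L$, the cocycle vanishes on the diagonal, and so $hm=m\rho(\trans h^{-1})$ for all $h\in G_0$. Thus $m$ intertwines two irreducible representations of dimensions $4$ and $2$. Hence $m=0$, and the image of $L$ in $G'$ is the subgroup $G_0^2$.

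It follows that the $G_0^2$-orbit of $(1,A,\tau)\Gamma'$ carries an invariant probability measure, namely the image of $\mu$. The stabilizer of this point is therefore a lattice in $G_0^2$. It is contained in $\Gamma_0\times A\Gamma_0A^{-1}$, hence has finite index in that group. So for some $N\in\Z^+$ it contains $(1,A\gamma A^{-1})$ both for $\gamma=u(N)$ and for $\gamma=u^-(N)$. Now
\begin{align*}
(1,A\gamma A^{-1},0)(1,A,\tau)=(1,A,\tau)\bigl(1,\gamma,(\gamma-1)A^{-1}\tau\bigr).
\end{align*}
Hence $NE_{12}A^{-1}\tau$ and $NE_{21}A^{-1}\tau$ lie in $M_3(\Z)$, which means that $NA^{-1}\tau\in M_3(\Z)$.

As $A$ is symmetric with determinant one, we have $A^{-1}J=JA$, and \eqref{TAUDEF} gives
\begin{align*}
A^{-1}\tau(\vecv,\vecv,\vecv)=\tfrac12Q(\vecv)JA\vecv.
\end{align*}
Thus $Q(\vecv)A\vecv\in\Q^2$ for every $\vecv\in\Z^2$. Taking the scalar product with $\vecv$, we find that $Q^2$ is rational on $\Z^2$, and hence has rational coefficients. The polynomial $Q(\vecb_1+t\vecb_2)/Q(\vecb_1)$ therefore has constant term $1$ and its square lies in $\Q[t]$. By the binomial series it lies in $\Q[t]$ itself. This again contradicts the irrationality of $Q$.
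\end{proof}

\section{Proof of Theorem \ref{EQUITHM}}\label{EQUISEC}

Fix $F\in\C_c(\scrA)$, and let $\chi\in\C_c(G_0)$ be non-negative with $\int\chi\,dg=1$. We define
\begin{align}\label{PHIDEF}
\Phi(g_1,g_2,m)=\sum_{b\in g_1\Gamma_0}\chi(b)\,F\bigl(g_2\Z^2+m\rho(\trans b^{-1})w_0\bigr).
\end{align}
This function is right $\Gamma$-invariant. Indeed, multiplication by $(\gamma_1,\gamma_2,m')\in\Gamma$ leaves $g_1\Gamma_0$ and $g_2\Z^2$ unchanged, and in the term with $b=g_1\gamma$ it changes the translation vector by $g_2m'\rho(\trans\gamma^{-1})w_0\in g_2\Z^2$. Since the fibers of $\pr$ are compact, $\Phi\in\C_c(X)$. Writing $b=h\gamma^{-1}$ and using \eqref{LAMBDAFORMULA} and \eqref{ORBIT}, we obtain
\begin{align}\label{PHIORBIT}
\Phi(hp_0)=\sum_{\gamma\in\Gamma_0}\chi(h\gamma^{-1})\,F(h\gamma^{-1}\Lambda_\gamma),\qquad h\in G_0.
\end{align}

\begin{lem}\label{MEANLEM}
We have $\int_X\Phi\,d\mu=\frac6{\pi^2}\int_{\scrA}F\,d\nu$.
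\end{lem}

\begin{proof}
By Lemma \ref{FIBERLEM}, the integral is unchanged if we replace $m$ by $m+tm'$ in \eqref{PHIDEF}, where $t>0$, and average over $m'\in M_3$ with respect to a non-degenerate Gaussian measure. For each $b$, the linear map $m'\mapsto m'\rho(\trans b^{-1})w_0$ from $M_3$ to $\R^2$ is onto, since the $W_3$-component of $w_0$ is non-zero. The translation vector therefore becomes uniformly distributed on $\R^2/g_2\Z^2$ as $t\to\infty$. Thus the averaged functions converge, pointwise and boundedly, to
\begin{align*}
\biggl(\sum_{b\in g_1\Gamma_0}\chi(b)\biggr)\int_{\R^2/g_2\Z^2}F(g_2\Z^2+\vecv)\,d\vecv.
\end{align*}
This is a function on $X_0^2$. By Lemma \ref{BASELEM} its integral is the product of the means of the two factors, which are $6/\pi^2$ and $\int F\,d\nu$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{EQUITHM}]
Assume first that the support of $\psi$ does not meet the hyperplane $\{g_{11}=0\}$, and consider
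\begin{align*}
I(T)=\frac1{T^2}\int_{G_0}\psi(T^{-1}h)\,\Phi(hp_0)\,dh.
\end{align*}
Substituting $h=u^-(y)a(rT)u(x)$ and using \eqref{HAAR}, we get
\begin{align*}
I(T)=\int_{\R^3}\psi\matr r{rx}{yr}{yrx+r^{-1}T^{-2}}\Phi\bigl(u^-(y)a(r)a(T)u(x)p_0\bigr)\,|r|\,dx\,dr\,dy.
\end{align*}
Here $|r|$, $|r|^{-1}$, $|x|$ and $|y|$ are bounded on the support of the integrand, independently of $T$. So we may omit the term $r^{-1}T^{-2}$, with an error which tends to zero. For fixed $r$ and $y$ we apply \eqref{SHAH} to the function $p\mapsto\Phi(u^-(y)a(r)p)$, which has the same $\mu$-integral as $\Phi$. Dominated convergence and Lemma \ref{MEANLEM} then give
\begin{align}\label{ILIMIT}
\lim_{T\to\infty}I(T)=\frac6{\pi^2}\int\psi\,d\omega\int_{\scrA}F\,d\nu.
\end{align}
On the other hand, by \eqref{PHIORBIT},
\begin{align*}
I(T)=\frac1{T^2}\sum_{\gamma\in\Gamma_0}\int_{G_0}\chi(b)\,\psi(T^{-1}b\gamma)\,F(b\Lambda_\gamma)\,db.
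\end{align*}
Given $\ve>0$, we choose $\chi$ with support so close to the identity that $\|b\|\leq2$ and
\begin{align*}
|\psi(bg)F(b\Lambda)-\psi(g)F(\Lambda)|<\ve,\qquad\forall g\in\Mat,\ \Lambda\in\scrA,
\end{align*}
whenever $\chi(b)\neq0$. Only $O(T^2)$ elements $\gamma$ contribute to the sum. Hence $I(T)$ differs by $O(\ve)$ from the normalized sum in \eqref{EQUITHMRES}. Since the limit in \eqref{ILIMIT} does not depend on $\chi$, we obtain \eqref{EQUITHMRES}.

For general $\psi$ and $0<\delta<1$, write $\psi=\psi_1+\psi_2$, where $\psi_1$ is of the above type, $|\psi_2|\leq|\psi|$, and $\psi_2$ is supported in $\{|g_{11}|\leq\delta\}$. We count the $\gamma$ with $\psi_2(T^{-1}\gamma)\neq0$ by means of \eqref{FIRSTROW}. Those with $\|\vece\|\leq\delta^{1/2}T$ number $O(\delta^{1/2}T^2)$, and the others number $O((\delta T+1)T\delta^{-1/2})$. So the contribution of $\psi_2$ to the left hand side of \eqref{EQUITHMRES} is $O(\delta^{1/2})$ for $T$ large. Its contribution to the right hand side also tends to zero with $\delta$, and the theorem follows.
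\end{proof}

\section{Bounds for short vectors and short sides}\label{BOUNDSEC}

Two truncations are needed before Theorem \ref{EQUITHM} can be applied to our counting problem: the number of points of $\Lambda_\gamma$ in a given set is unbounded, and so is the relevant range of $T^{-1}\gamma$. We deal with these in turn.

\begin{lem}\label{HEIGHTLEM}
For any $T\geq1$ and $K\geq1$,
\begin{align}\label{HEIGHTLEMRES}
\sum_{\substack{\gamma\in\Gamma_0,\ \|\gamma\|\leq T\\ \kappa(\Lambda_\gamma)\geq K}}\kappa(\Lambda_\gamma)\ll\frac{T^2}K.
\end{align}
\end{lem}

\begin{proof}
By a dyadic decomposition it suffices to prove that the sum has $O(T^2K^{-2})$ terms, and here we may assume $K\geq2$. Fix an open neighborhood $\scrO$ of the identity in $G_0$, consisting of elements of norm $\leq2$, such that the sets $\scrO\gamma$ $(\gamma\in\Gamma_0)$ are pairwise disjoint. If $\gamma$ occurs in the sum then $\|\gamma\vecv\|\leq K^{-1}$ for some non-zero $\vecv\in A\Z^2$, and so $\scrO\gamma$ is contained in
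\begin{align*}
S_{\vecv}=\{g\in G_0:\|g\|\leq2T,\ \|g\vecv\|\leq2K^{-1}\}.
\end{align*}
Since $\|g^{-1}\|=\|g\|$, this set is empty unless $\|\vecv\|\leq4T/K$. To bound its measure we may rotate $\vecv$ to $\|\vecv\|\vecb_1$. The first column $\vecc$ of any $g\in S_{\vecv}$ then satisfies $\|\vecc\|\leq2/(K\|\vecv\|)$, and the description of $dg$ below \eqref{HAAR} shows that the measure of $S_{\vecv}$ is
\begin{align*}
\ll\int_{\|\vecc\|\leq2/(K\|\vecv\|)}\frac T{\|\vecc\|}\,d\vecc\ll\frac T{K\|\vecv\|}.
\end{align*}
The sum of this bound over $\vecv\in A\Z^2$ with $0<\|\vecv\|\leq4T/K$ is $O(T^2K^{-2})$.
\end{proof}

The next lemma is a form of the standard non-divergence estimate for horocycles; cf.\ \cite{Dani}.

\begin{lem}\label{HOROLEM}
For any lattice $\Lambda$ of covolume one and any $S\geq1$,
\begin{align*}
\sum_{|n|\leq S}\kappa(u^-(n)\Lambda)\ll\kappa(\Lambda)\,S\log(2S).
\end{align*}
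\end{lem}

\begin{proof}
Put $\ell=\kappa(\Lambda)^{-1}\leq1$, and let $0<\delta\leq\ell/4$. Consider the primitive vectors $\vecv=\trans(v_1,v_2)\in\Lambda$, taken up to sign, for which there is an integer $n_{\vecv}\in[-S,S]$ with $\|u^-(n_{\vecv})\vecv\|\leq\delta$. We have $u^-(t)\vecv=\trans(v_1,v_2+tv_1)$ and $\|\vecv\|\geq\ell$. Hence each such $\vecv$ satisfies $\ell/(2S)\leq|v_1|\leq\delta$, and there are at most $3\delta/|v_1|$ integers $n$ with $\|u^-(n)\vecv\|\leq\delta$.

The interval $\{t:|t-n_{\vecv}|\leq\ell/(2|v_1|)\}$ is contained in $[-2S,2S]$, and on it we have $\|u^-(t)\vecv\|<1$. A lattice of covolume one cannot contain two independent vectors of length less than one, so these intervals are pairwise disjoint. Hence $\sum_{\vecv}\ell/|v_1|\leq4S$, and
\begin{align}\label{HOROLEMPF}
\#\{|n|\leq S:\kappa(u^-(n)\Lambda)\geq\delta^{-1}\}\leq12\,\delta\,\kappa(\Lambda)S.
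\end{align}
Every term in our sum is at most $(1+S)\kappa(\Lambda)$. The terms which are $\leq4\kappa(\Lambda)$ contribute $O(\kappa(\Lambda)S)$, and by \eqref{HOROLEMPF} so does each of the remaining $O(\log(2S))$ dyadic ranges.
\end{proof}

For $g=[\vece,\vecf]\in\Mat$ we set
\begin{align*}
P(g)=\tfrac14Q(\vece)Q(\vecf)Q(\vecf-\vece),\qquad s(g)=\min\bigl(\|\vece\|,\|\vecf\|,\|\vecf-\vece\|\bigr).
\end{align*}

\begin{lem}\label{SIDELEM}
For any $T\geq1$ and $0<\eta\leq1$,
\begin{align*}
\sum_{\substack{\gamma\in\Gamma_0,\ P(\gamma)\leq T^6\\ s(\gamma)\leq\eta T}}\kappa(\Lambda_\gamma)\ll\eta^{1/3}T^2.
\end{align*}
\end{lem}

\begin{proof}
The map $[\vece,\vecf]\mapsto[\vecf-\vece,-\vece]$ is left multiplication by an element of $\Gamma_0$ of order three. It permutes the three sides cyclically, up to sign. Hence it preserves $P$ and $s$, and it changes $\kappa(\Lambda_\gamma)=\kappa(\gamma A\Z^2)$ by a bounded factor. We may therefore restrict to $\gamma=[\vece,\vecf]$ with $\|\vece\|\leq\eta T$.

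Write $\gamma=u^-(n)\gamma_{\vece}$. If $|n|\geq2$ then both $\|\vecf\|$ and $\|\vecf-\vece\|$ are at least $(|n|-\frac32)\|\vece\|$, so that $P(\gamma)\gg n^4\|\vece\|^6$. Thus in all cases $|n|\ll(T/\|\vece\|)^{3/2}$. We apply Lemma \ref{HOROLEM} to the sum over $n$. We then split the sum over $\vece$ into ranges $U/2<\|\vece\|\leq U$, where $U=2^{-i}\eta T\geq1$ and $i\geq0$. In each range, Lemma \ref{HEIGHTLEM} with $K=1$ gives $\sum_{\vece}\kappa(\gamma_{\vece}A\Z^2)\ll U^2$. Hence the total is
\begin{align*}
\ll\sum_UU^2\Bigl(\frac TU\Bigr)^{3/2}\log\frac{2T}U\ll T^2\sum_U\Bigl(\frac UT\Bigr)^{1/3}\ll\eta^{1/3}T^2.
\end{align*}
\end{proof}

\section{Application to triples of values}\label{APPLSEC}

\subsection{Triangles of area $\frac12$}

Let $\Omega$ be as in Theorem \ref{COUNTTHM}, and put
\begin{align*}
n_\Omega(\Lambda)=\#(2\Lambda\cap\Omega)\quad(\Lambda\in\scrA),\qquad C_0=\frac{9\,\mathrm B(\frac13,\frac13)}{2^{1/3}\,\pi}.
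\end{align*}

\begin{prop}\label{COUNTPROP}
We have
\begin{align}\label{COUNTPROPRES}
\lim_{T\to\infty}\frac1{T^2}\sum_{\gamma\in\Gamma_0,\ P(\gamma)\leq T^6}n_\Omega(\Lambda_\gamma)=C_0|\Omega|.
\end{align}
\end{prop}

\begin{proof}
Fix $0<\eta<1$ and $K>1$. The set $\scrD_\eta=\{g\in\Mat:P(g)\leq1,\ s(g)\geq\eta\}$ is compact, and its boundary has $\omega$-measure zero. The function $n_\Omega\cdot1_{\{\kappa\leq K\}}$ is bounded and compactly supported. It is continuous $\nu$-almost everywhere, since $2\Lambda$ avoids $\partial\Omega$ for almost every $\Lambda$. Hence Theorem \ref{EQUITHM} extends, by approximation from above and below, to $\psi=1_{\scrD_\eta}$ and $F=n_\Omega\cdot1_{\{\kappa\leq K\}}$.

Note that $P$ is homogeneous of degree six. By \eqref{COUNTBOUND} and Lemmata \ref{HEIGHTLEM} and \ref{SIDELEM}, the terms omitted in this way contribute $O_\eta(K^{-1})+O(\eta^{1/3})$ to the normalized sum in \eqref{COUNTPROPRES}, uniformly in $T\geq1$. Letting first $T\to\infty$, then $K\to\infty$ and finally $\eta\to0$, we find that the limit in \eqref{COUNTPROPRES} exists and equals
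\begin{align*}
\frac6{\pi^2}\,\omega(\{P\leq1\})\int_{\scrA}n_\Omega\,d\nu.
\end{align*}
Averaging over translations gives $\int n_\Omega\,d\nu=\frac14|\Omega|$. Furthermore $P([\vece,y\vece])=\frac14y^2(y-1)^2Q(\vece)^3$, and the ellipse $\{Q\leq t\}$ has area $\pi t$. Therefore
\begin{align*}
\omega(\{P\leq1\})=4^{1/3}\pi\int_\R|y(y-1)|^{-2/3}\,dy=4^{1/3}\pi\cdot3\,\mathrm B(\tfrac13,\tfrac13),
\end{align*}
where the intervals $(-\infty,0)$, $(0,1)$, $(1,\infty)$ are seen to contribute equally by substituting $y\mapsto1-y$ and $y\mapsto1/y$. Multiplying out, we obtain $C_0|\Omega|$.
\end{proof}

\subsection{Proof of Theorem \ref{COUNTTHM}}\label{GENERALSEC}

We begin with the case $\det A=D=1$. By \eqref{DIFF}, $n_\Omega(\Lambda_\gamma)$ is the number of $\vecx\in\Z^2$ for which the vector $\vecd$ on the left hand side of \eqref{DIFF} lies in $\Omega$. It remains to compare $Q_{\vecalf}(\vecx)$ with $P(\gamma)$ for such $\vecx$.

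Let $\vecc\in\R^2$ be the unique vector satisfying $Q(\vecc)=Q(\vecc+\vece)=Q(\vecc+\vecf)$. Then $Q(\vecc)^{1/2}$ is the circumradius, in the metric defined by $Q$, of a triangle of area $\frac12$ with sides $\vece,\vecf,\vecf-\vece$. The circumradius is the product of the side lengths divided by four times the area, and so $Q(\vecc)=P(\gamma)$. Also, by \eqref{DIFF},
\begin{align*}
\vecx-\vecalf=\vecc+\tfrac12A^{-1}\gamma^{-1}\vecd.
\end{align*}
Two of the three sides have length $\gg\|\gamma\|$ and the third has length $\geq1$; hence $\|\gamma^{-1}\|=\|\gamma\|\ll P(\gamma)^{1/4}$. It follows that
\begin{align*}
Q_{\vecalf}(\vecx)^{1/2}=P(\gamma)^{1/2}+O\bigl(P(\gamma)^{1/4}\bigr).
\end{align*}
Thus for any fixed $0<\ve<1$ and all large $E$, the number $N_1(\Omega,E)$ lies between the sums of $n_\Omega(\Lambda_\gamma)$ over $P(\gamma)\leq(1-\ve)E$ and over $P(\gamma)\leq(1+\ve)E$. Proposition \ref{COUNTPROP} now gives $E^{-1/3}N_1(\Omega,E)\to C_0|\Omega|$.

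Next let $D=1$ and let $\Delta=\det A$ be arbitrary. The count is unchanged if we multiply each of $Q$, $\Omega$, $E$ by $\Delta^{-1/2}$. Hence the limit equals $C_0\Delta^{-7/6}|\Omega|$.

Finally let $D$ be arbitrary. For any triple counted by $N_D(\Omega,E)$, the vectors $\vecy-\vecx$, $\vecz-\vecx$ form a positively oriented basis of one of the $\sigma_1(D)$ sublattices of index $D$ in $\Z^2$. The three points lie in one of the $D$ cosets of that sublattice. Write such a coset as $\vecv+\beta\Z^2$, with $\beta$ an integer matrix of determinant $D$. The triples which belong to it are exactly those counted by $N_1(\Omega,E)$ for the form $Q\circ\beta$ and the shift $\beta^{-1}(\vecalf-\vecv)$. This form is irrational, with determinant $D^2\Delta$. Hence
\begin{align*}
\lim_{E\to\infty}E^{-1/3}N_D(\Omega,E)=D\sigma_1(D)\cdot C_0(D^2\Delta)^{-7/6}|\Omega|,
\end{align*}
which is \eqref{COUNTTHMRES}.\hfill$\square$

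\subsection{Proofs of the corollaries}

\begin{proof}[Proof of Corollary \ref{DENSECOR}]
If $Q$ is irrational, we apply Theorem \ref{COUNTTHM} with $\vecalf=\bn$ and with $\Omega$ an arbitrary open disc. Otherwise the values of $Q$ on $\Z^2$ lie in $c\Z$ for some $c>0$, and the set in question is discrete.
\end{proof}

\begin{proof}[Proof of Corollary \ref{GAPCOR}]
Apply Theorem \ref{COUNTTHM} with $\Omega=(0,\ve)\times(\ve,2\ve)$. This yields infinitely many triples with
\begin{align*}
Q_{\vecalf}(\vecx)<Q_{\vecalf}(\vecy)<Q_{\vecalf}(\vecz)<Q_{\vecalf}(\vecx)+2\ve.
\end{align*}
Only finitely many of them have $Q_{\vecalf}(\vecx)$ below any given bound, and \eqref{GAPCORRES} follows. For a torus whose form is a multiple of a rational form, the gaps between distinct eigenvalues are bounded away from zero.

The Dirichlet eigenvalues of a rectangle with sides $\ell_1,\ell_2$ are the values of $Q(\vecx)=\pi^2(\ell_1^{-2}x_1^2+\ell_2^{-2}x_2^2)$ at integer vectors with $x_1x_2\neq0$. They include the values at vectors with two odd coordinates, that is, all values of $4Q_{\vecalf}$ with $\vecalf=\trans(\frac12,\frac12)$. The last statement therefore follows from the first.
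\end{proof}

\end{document}
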